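# Secondary terms for quartic fields and for 2-torsion in class groups of cubic fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Taniguchi–Thorne [TT] found secondary terms of order X^{5/6} in the number of cubic fields and in the total 3-torsion of quadratic class groups. The field count was obtained independently by Bhargava–Shankar–Tsimerman [BST]. We prove the quartic analogues of both theorems.

An étale quartic ℚ_p-algebra is *overramified* if its splitting type is (1²1²), (2²) or (1⁴). A *specification* Σ consists of:

- a signature;
- a finite set 𝒫 ⊇ {2,3} of primes, with a set of allowed algebras at each;
- an arbitrary set 𝒪 of other primes, at which overramification is forbidden.

Let 𝓕(Σ) be the set of S₄-quartic fields satisfying Σ, up to isomorphism.

**Previous results.** Bhargava [B2] found the main terms for S₄-quartic fields and for 2-torsion in cubic class groups. The best error term I know of in either problem is O(X^{23/24+ε}), due to Belabas–Bhargava–Pomerance [BBP].

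Shankar and Tsimerman obtained a secondary term for *smoothed* field counts. For finite 𝒪 and fixed smooth compactly supported ψ, with Mellin transform ψ̃, they proved [ST2, Theorem 1] that

$$\sum_{K\in\mathcal F(\Sigma)}\psi(|D_K|/X)=C_1(\Sigma)\tilde\psi(1)X+C_{5/6}(\Sigma)\tilde\psi(5/6)X^{5/6}+O(X^{13/16+\varepsilon}).\tag{1}$$

Their constants are given by explicit Euler products. In the remarks ending [ST1, §1] they leave the unsmoothed count open and defer the 2-torsion problem to future work. Landau's method gives only the exponent 11/13 > 5/6, even before sieving. As they point out, for a region bounded by a quadric in twelve variables the exponent 5/6 cannot be beaten at all.

**Theorem 1.** For every specification Σ,

$$\#\{K\in\mathcal F(\Sigma):|D_K|\le X\}=C_1(\Sigma)X+\tfrac65C_{5/6}(\Sigma)X^{5/6}+O_{\Sigma,\varepsilon}\big(X^{\frac56-\frac1{5400}+\varepsilon}\big).$$

For infinite 𝒪, the constants are the limits of those for 𝒪∩[1,y] as y→∞, and these limits exist.

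**Theorem 2.** As k runs over cubic fields,

$$\sum_{0<\pm D_k\le X}|\mathrm{Cl}_k[2]|=\alpha^\pm X+\beta^\pm X^{5/6}+O_\varepsilon\big(X^{\frac56-\frac1{5400}+\varepsilon}\big),$$

where α⁺ = 5/(48ζ(3)), α⁻ = 3/(8ζ(3)), and

$$\beta^\pm=K^\pm\frac{4\zeta(1/3)}{5\Gamma(2/3)^3\zeta(5/3)}+\frac65C_{5/6}(\Sigma^\pm).$$

Here K⁺ = 1 and K⁻ = √3. The specification Σ⁺ (resp. Σ⁻) requires four (resp. two) real places and forbids overramification at every prime.

**Method.** The main new fact is that the discriminant D is uniformly unlike a power of a quadric: every nonzero directional derivative of D^{1/12} has Hessian of rank at least five. This makes van der Corput differencing strong enough to pass 5/6, uniformly over the lattices in the sieve. A positivity argument handles the cusps.

We use Bhargava's averaging method, the switching of [BST], and a refinement of the splitting of the nonmaximality condition in [ST1]. Hough–Lee [HL] earlier applied van der Corput's method to the cubic Shintani zeta function. Formula (1) is used only to identify the main terms. The exponent is not optimized.

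Implied constants may depend on ε and 𝒫, but never on 𝒪. We write e(z) = e^{2πiz}.

## 2. Background

Let V be the space of pairs x = (A,B) of ternary quadratic forms, with coefficients a_{ij}, b_{ij}. Let G be the image of GL₂×GL₃ in GL(V). The discriminant D has degree 12, and D(gx) = det_V(g)D(x).

Identify V with its dual by the trace pairing, and write g* = g^{−T}. The dual lattice V*_ℤ agrees with V_ℤ at odd primes. The map ∇log D is a diffeomorphism of {D≠0}, and D(∇log D(x)) = c/D(x) for a constant c ≠ 0.

**Parametrization [B1, WY].** Each x defines, equivariantly, a quartic ring of discriminant D(x) whose structure constants are quadratic in x.

- Over ℚ, ℚ_p or ℝ, nondegenerate orbits correspond to étale quartic algebras K, with stabilizer Aut K.
- Over ℤ or ℤ_p, the points giving the maximal order of K form one orbit, with the same stabilizer. In V(ℤ_p) this orbit has measure ≍ |D_K|_p.
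- The splitting type of a maximal x is that of the intersection of its two conics modulo p.
- The nonmaximal set has measure p^{−2}+2p^{−3}+O(p^{−4}).

**Zeta functions** ([SS, Sa]; see also [ST2, §2.3]). Let φ be a periodic G(ℤ)-invariant function on V_ℤ, and write

$$\phi(x)=\sum_{y\in V_{\mathbb Q}/V^*_{\mathbb Z}}\hat\phi(y)e(-\langle x,y\rangle).$$

Let ξ(φ,s) be the sum of φ(x)|Stab x|^{−1}|D(x)|^{−s} over integral orbits of our signature. Put β(s) = (s−1)⁴(s−5/6)²(s−3/4)². Then βξ is entire and of finite order in vertical strips. Its functional equation gives, uniformly in φ,

$$\xi(\phi,-\varepsilon+it)\ll(1+|t|)^{O(1)}\sum_{y\in G(\mathbb Z)\backslash V_{\mathbb Q},\ D(y)\neq0}|\hat\phi(y)|\,|D(y)|^{-1-\varepsilon}.\tag{2}$$

**Lemma 3.**

(a) Count, with weight 1/|Aut K|, the étale quartic algebras that satisfy Σ, have |D_K| ≤ X, and are not S₄-fields. The result is c₀X log X + c₁X + c₂X^{5/6} + O(X^{0.79}), with c_i ≪ 1.

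(b) There are ≪ X^{1+ε}/Z quartic fields with |D_K| ≤ X having a quadratic subfield k with |D_k| ≥ Z.

(c) For squarefree n prime to 6, the sum of |D_K|^{−1−ε} over étale quartic algebras overramified at all p | n is ≪ n^{−2+ε}.

*Proof.* (a) There are O(X^{0.779}) A₄-fields [B+]. Algebras ℚ×(cubic field) are never overramified, and [TT, Theorem 1.3] counts them with error O(X^{7/9+ε}).

Every remaining K is quadratic over an étale quadratic algebra k, with |D_K| = D_k² N𝔡, where 𝔡 is the relative discriminant. This structure is unique apart from O(X^{1/2+ε}) algebras.

We argue as in [CDO]. Poisson summation for the Hilbert pairing writes Σ_{K/k}N𝔡^{−s} as a sum of Euler products, indexed by the b ∈ k^×/k^{×2} with even valuations outside 𝒫. By genus theory there are O(|D_k|^ε) of these. The factor at p ∉ 𝒫 is Σχ_b(𝔞)N𝔞^{−s}, summed over the allowed local discriminants 𝔞. So each product is L(s,χ_b) times a function bounded on Re s ≥ 2/3.

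By the convexity bound, the sum over k converges in that half-plane. It has only a pole of order at most 2 at s = 1, and is O(|s|^{1/3+ε}) away from the pole. Since the coefficients are nonnegative, the usual smoothing argument gives the error O(X^{3/4+ε}).

(b), (c) Each pair (k,𝔡) arises from O(|D_K|^ε) algebras, and an overramified prime divides D_k or 𝔡. This proves (b), and (c) for these algebras. The algebras ℚ×(cubic field) occur only for n = 1, where the sum converges.

An S₄- or A₄-field with cubic resolvent k has D_K = D_k f², and overramified primes divide f. Each pair (k,f) arises from O(f^ε|Cl_k[2]|) fields, and |Cl_k[2]| has bounded mean [B2, §3]. This proves (c). ∎

## 3. An exponential sum

**Lemma 4.** Let φ₀ be a branch of D^{1/12} near a point where D ≠ 0. For every h ≠ 0, the Hessian of ∂_hφ₀ at that point has rank at least 5.

*Proof.* Notation in this proof is local. Since G(ℂ) is transitive on {D≠0}, it suffices to treat one complex point, where we normalize φ₀ = 1.

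*Taylor expansion.* The entries of the matrix uA+vB are linear forms in u, v. Call the diagonal entries l_j and the opposite off-diagonal entries m_j, for j ∈ ℤ/3. With ϖ = e(1/3), introduce coordinates by

$$l_j=z+\varpi^jU_1+\varpi^{-j}U_2,\qquad m_j=\varpi^ja_ju+\varpi^{-j}b_jv,\qquad z=z_1u+z_2v,$$
$$U_1=(1+\tau+n)u+n_1v,\qquad U_2=n_2u+(1+\tau-n)v.$$

Put ζ_j = ϖ^{−j}z₁+ϖ^jz₂ and θ_j = ϖ^{−j}n₁+ϖ^jn₂. We expand at the origin, writing O_k for terms of order at least k.

First take U₁ = u and U₂ = v. Write

$$l_0l_1l_2-\sum l_jm_j^2+2m_0m_1m_2=c_0u^3+3c_1u^2v+3c_2uv^2+c_3v^3.$$

Then

$$c_0=1+z_1^3-\sum(1+\varpi^{-j}z_1)a_j^2+2a_0a_1a_2,\qquad c_1=-z_1-\tfrac13\sum\varpi^j(a_j^2+2a_jb_j)+O_3,$$

and symmetrically for c₃ and c₂. The formula for the discriminant of a cubic gives

$$6\log\varphi_0=\log(c_0c_3)-3c_1c_2+2c_1^3+2c_2^3+O_4.$$

Therefore

$$6\varphi_0=6-3z_1z_2-\sum(a_j^2+b_j^2)-z_1^3-z_2^3-\sum\zeta_j(a_j+b_j)^2+2a_0a_1a_2+2b_0b_1b_2+O_4.$$

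In general, let Z be the matrix with columns U₁, U₂. Then φ₀(Z,z,m) = (det Z)^{1/2}φ₀(I,Z^{−1}z,Z^{−1}m). With s_j = a_j+b_j and d_j = a_j−b_j, the cubic part of 6φ₀ is therefore C′+C″, where

$$C'=3\tau(n_1n_2+z_1z_2)+3n_1z_1^2+3n_2z_2^2-z_1^3-z_2^3+\tfrac12\sum(\tau+\theta_j-2\zeta_j)s_j^2+\tfrac12s_0s_1s_2,$$
$$C''=\tfrac12\sum\big[(\tau-\theta_j)P_j+s_jP'_j\big],\qquad P_j=d_j^2+2n^2,\quad P_j'=4nd_j+d_{j+1}d_{j+2}.$$

Suppose that the Hessian H of C′+C″ has rank at most 4 at a nonzero point, whose coordinates we denote by the same letters. Let H′ be the 8×8 Hessian of C′. Its block in the variables (τ,n₁,n₂,z₁,z₂) is

$$H_0=3\begin{pmatrix}0&n_2&n_1&z_2&z_1\\ n_2&0&\tau&2z_1&0\\ n_1&\tau&0&0&2z_2\\ z_2&2z_1&0&2n_1-2z_1&\tau\\ z_1&0&2z_2&\tau&2n_2-2z_2\end{pmatrix}.$$

This block has rank at least 3 unless it vanishes:

- If τ ≠ 0, scale so that τ = 1. The Schur complement of the (n₁,n₂)-block of H₀/3 contains the entries −2n₁n₂, 2n_i−2z_i and 1−4z₁z₂. They cannot all vanish.
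- If τ = 0 and z₁ ≠ 0, use rows τ,n₁,z₁ and columns n₁,z₁,z₂.
- If τ = z₁ = z₂ = 0 and n₁ ≠ 0, use the principal minor on τ,n₂,z₁.

The other cases are symmetric. If H₀ = 0 and s ≠ 0, then rank H′ ≥ 4. Indeed, the off-diagonal block of H′ has rank #{j : s_j ≠ 0}. If only s₀ is nonzero, the (s₁,s₂)-block adds 2, so the rank is exactly 4.

*Case 1: n = d = 0.* Then H = H′⊕H″, where H″ is the Hessian of C″ in (n,d). Since rank H′ ≥ 3, we have rank H″ ≤ 1. So C″, as a quadratic form in (n,d), is a square (λn+Σλ_jd_j)². Comparing coefficients gives

$$\lambda^2=2\sum\lambda_j^2,\qquad \lambda\lambda_j=4\lambda_{j+1}\lambda_{j+2}.$$

If λ ≠ 0, the λ_j² coincide and equal both λ²/6 and λ²/16, which is impossible. So λ = 0, and then all λ_j = 0. Thus only z is nonzero at our point. At least two ζ_j are then nonzero, so rank H′ ≥ 3+2, a contradiction.

*Case 2: (n,d) ≠ 0.* The gradients of the six quadrics P_j, P′_j span a space of dimension at least 3. Up to cyclic symmetry, use:

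- P₀, P₁, P₂ if d₀d₁d₂ ≠ 0;
- P₁, P₂, P′₁ if d₀ = 0 ≠ d₁d₂;
- P₀, P₁, P′₀, P′₁ if d₁ = d₂ = 0.

So the block of H pairing (n,d) with the other variables has rank at least 3. The rows z₁, z₂ vanish in this block. Hence these two rows of H satisfy a nontrivial relation, with coefficients e₁, e₂ say.

Columns τ,n₁,n₂ of the relation force z₁ = z₂ = 0. The remaining columns give

$$2n_1e_1+\tau e_2=\tau e_1+2n_2e_2=0,\qquad(\varpi^{-j}e_1+\varpi^je_2)s_j=0.$$

Thus τ² = 4n₁n₂, and we may assume s₁ = s₂ = 0. There are four possibilities.

- *τ ≠ 0.* Deleting row and column s₀ from H′ leaves diagonal blocks on (τ,n₁,n₂), (z₁,z₂) and (s₁,s₂). The first has rank 3 and the second is nonzero. So is the third, since θ₁ = θ₂ = −τ would give 6n₁n₂ = Σθ_j² = 6τ². The rank is at least 5.
- *τ = 0 and one n_i ≠ 0.* Then e_i = 0, so s = 0. All θ_j are nonzero, so rank H′ ≥ 6.
- *τ = n₁ = n₂ = s₀ = 0.* Then H′ = 0, so rank H ≥ 2·3.
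- *τ = n₁ = n₂ = 0 ≠ s₀.* Then rank H′ = 4. The combination (row τ)+½(row z₁) vanishes on H′ but equals (6n,d₀,d₁,d₂) ≠ 0 in the other columns. So rank H ≥ 5.

Each is a contradiction. ∎

For a lattice Λ ⊂ V_ℝ, let ℓ₁ ≤ … ≤ ℓ₁₂ be the reciprocals of its successive minima. Put

$$M=1/\mathrm{covol}(\Lambda)\asymp\ell_1\cdots\ell_{12},\qquad \ell=(\ell_1\ell_2\ell_3)^{1/3}.$$

Then ℓ₁⋯ℓ_k ≥ ℓ^k for k ≥ 3.

**Proposition 5.** Let W have bounded derivatives of each order and support in a fixed compact subset of {D≠0}. Let |τ| ≍ T, S ≥ 1 and λ = T(S²/M)^{1/12}. Suppose that

$$\ell_1\gg S^{4/5},\qquad T/\ell_{12}\gg S^{4/5},\qquad \ell^5\gg S^2\lambda^{5/2}.\tag{3}$$

Then, uniformly in y₀,

$$\sum_{y\in y_0+\Lambda}W(y)\,e(\tau|D(y)|^{1/12})\ll M/S.$$

*Proof.* Put φ₀ = |D|^{1/12} and ρ = c(S²/M)^{1/12} ≪ c, where c is a small constant. By pigeonhole, Λ has ≫ S² points of length at most ρ. Average over these shifts and apply Cauchy–Schwarz. The diagonal contributes O(M²/S²) to the square of the sum. It therefore suffices to prove

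$$\sum_y W(y+h)\overline{W(y)}\,e\big(\tau(\varphi_0(y+h)-\varphi_0(y))\big)\ll M/S^2\tag{4}$$

for h ∈ Λ with 0 < |h| ≤ 2ρ.

Write the phase as μF with μ = T|h|, so that S^{4/5} ≪ μ ≪ λ. The derivatives of F are bounded. By Lemma 4 and compactness, the fifth largest singular value of its Hessian is ≫ 1 if c is small.

Using a reduced basis, make a bounded linear change of variables, with bounded inverse, that takes Λ to ∏ℓ_i^{−1}ℤ. A symmetric matrix of rank r has a nonzero principal r×r minor. So, after a partition of unity of bounded size, we may assume that a fixed principal minor of the Hessian, on a set I with |I| ≥ 5, has absolute value ≫ 1.

Apply Poisson summation in the variables of I. By stationary phase each integral is O(μ^{−|I|/2}), with rapid decay for frequencies beyond O(μ). Summing trivially over the other variables bounds the left side of (4) by

$$M\prod_{i\in I}\frac{\mu^{1/2}}{\min(\ell_i,\mu)}.$$

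The factors decrease with i, so it suffices to show that the product of the first five is O(S^{−2}). Equivalently, we need ℓ₁⋯ℓ_k μ^{5/2−k} ≫ S² for 0 ≤ k ≤ 5.

For k ≤ 2 this follows from ℓ₁, μ ≫ S^{4/5}. For k ≥ 3 the quantity is ≫ ℓ^kλ^{5/2−k}. This is a weighted geometric mean of ℓ^{5/2} and ℓ⁵λ^{−5/2}, both of which are ≫ S². ∎

## 4. Local sieve weights

Fix p ∉ 𝒫. Define sublattices of V(ℤ_p) as follows. The last column is the order of magnitude of the number of G(ℤ_p)-translates.

| Lattice | Conditions | Index | Translates |
|---|---|---|---|
| 𝓛₁ | a₁₁ ≡ 0 (p²); a₁₂, a₁₃, b₁₁ ≡ 0 (p) | p⁵ | p³ |
| 𝓛₂ | a₁₁, a₁₂, a₂₂, b₁₁, b₁₂, b₂₂ ≡ 0 (p) | p⁶ | p² |
| 𝓛₃ | a₁₁, a₁₂, a₂₂ ≡ 0 (p²); a₁₃, a₂₃ ≡ 0 (p) | p⁸ | p⁴ |
| 𝓛₄ | A ≡ 0 (p) | p⁶ | p |
| 𝓛₅ | a₁₁, a₁₂, a₁₃, a₂₂, a₂₃ ≡ 0 (p) | p⁵ | p³ |
| 𝓛₆ | 𝓛₁ ∩ 𝓛₅ | p⁷ | p⁴ |
| 𝓛₇ | 𝓛₁ ∩ 𝓛₄ | p⁸ | p³ |

Let ν_i(x) be the number of translates of 𝓛_i containing x. Write x̄_α, for α ∈ ℙ¹(𝔽_p), for the members of the pencil of conics modulo p. Translates of 𝓛₁ are indexed by (α,v) ∈ ℙ¹(𝔽_p)×ℙ²(𝔽_p).

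Let Φ be the indicator of the nonmaximal set. By [B1, §4.2], Φ = 1 exactly when ν₁+ν₂+ν₃+ν₄ > 0. Let Φ′ be the indicator of "nonmaximal or overramified". A maximal x is overramified exactly when all base points of its pencil have even multiplicity. This happens exactly when the pencil contains a double line, that is, when ν₅ > 0.

Let b be the indicator that the reductions of A and B are linearly dependent, contain a common line, or have a common singular point. Then ∫b ≪ p^{−4}. Also b ≤ Φ: at a common singular point v, some member satisfies x_α(v) ≡ 0 (p²).

Suppose b = 0, so that ν₂ = ν₄ = 0. If x lies in the translate (α,v) of 𝓛₁, then v is a base point at which x̄_α is singular, and v determines α. If there are two such points v, both corresponding members contain the line joining them. They therefore coincide and are a double line. This leaves two cases.

- If no member is a double line, then ν₃ = ν₅ = ν₆ = 0 and Φ = Φ′ = ν₁.
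- Otherwise exactly one member is a double line, say A ≡ a₃₃x₃². Then Φ′ = ν₅ = 1 and ν₆ = ν₁. Let A₁ and B₁ ≠ 0 be the reductions of A/p and B on the line x₃ = 0. Now ν₁ counts their common rational zeros, and ν₃ is the indicator of A₁ ∈ 𝔽_pB₁. Hence Φ = ν₁+cν₃, where c = 1−#{rational zeros of B₁} ∈ {0,±1} depends only on x mod p.

It follows that the indicator of the set allowed by Σ at p is 1−ψ₁+ψ₂+ψ₃, where

$$\begin{aligned}p\notin\mathcal O:&\quad\psi_1=\nu_1,&&\psi_2=0,&&\psi_3=b(\nu_1-1)-(1-b)c\nu_3;\\ p\in\mathcal O:&\quad\psi_1=\nu_1+\nu_5,&&\psi_2=\nu_6+(p^2+p)\nu_4,&&\psi_3=b(\psi_1-\psi_2-1).\end{aligned}$$

We have ν₆ ≤ ν₁+pν₇. Moreover, ν₅−(p²+p)ν₄ counts the members of rank at most 1, and there are at most two of these if ν₄ = 0. So in both cases

$$|\psi_3|\le\psi_3^+:=b+b\nu_1+\nu_3+p\nu_4+p\nu_7.$$

Since ∫ν₁ = (p+1)(p²+p+1)p^{−5} = ∫Φ+O(p^{−4}), the identity for p ∉ 𝒪 gives ∫bν₁ ≪ p^{−4}. Hence

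$$\int\psi_1\ll p^{-2},\qquad\int\psi_2\ll p^{-3},\qquad\int\psi_3^+\ll p^{-4}.\tag{5}$$

The Fourier transform of a lattice indicator has L¹-norm 1. Suppose the lattice has image of size p^r modulo p, and multiply its indicator by a bounded function of x mod p. By Parseval on that image, the L¹-norm becomes O(p^{r/2}). We have r ≤ 8 for each 𝓛_i, and r = 12 for V(ℤ_p). Therefore

$$\int|\hat\psi_1|\ll p^3,\qquad\int|\hat\psi_2|\ll p^4,\qquad\int|\hat\psi_3|+\int|\widehat{\psi_3^+}|\ll p^8.\tag{6}$$

For an étale quartic K/ℚ_p, let x_K be a maximal point. Define Z_K(ψ) to be the integral of |ψ| over G(ℚ_p)x_K, divided by the measure of G(ℤ_p)x_K. For G(ℤ_p)-invariant ψ,

$$Z_K(\psi)=\sum_{g\in G(\mathbb Z_p)\backslash G(\mathbb Q_p)}|\psi(gx_K)|\,|{\det}_Vg|_p\ \ll\ |D_K|_p^{-1}\int|\psi|.\tag{7}$$

Say that ψ has *size a* if Z_K(ψ) is O(p^a) for unramified K, O(p^{a+2}) for overramified K, and O(p^{a+1}) for all other K.

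**Proposition 6.** We have Z_K(1_{V(ℤ_p)}) = 1+O(p^{−2}). The functions ψ₁, ψ₂, ψ₃⁺ have sizes −2, −3, −4. The Fourier transforms of ψ₁, ψ₂, ψ₃, ψ₃⁺ have sizes 3, 7, 11, 11.

*Proof.* The unramified case follows from (5)–(7). So do the claims for the last three Fourier transforms, since v_p(D_K) ≤ 3. Write Z = Z_K and z = Z(1_{V(ℤ_p)}) = 1+Z(Φ).

Consider the following elements of G(ℚ_p), whose determinants are p^{−2}, p^{−4}, p^{−4}, p^{−6}:

$$\gamma_1x=(A,pB)(x_1/p,x_2,x_3),\qquad\gamma_2x=p^{-1}(A,B)(x_1,x_2,px_3),$$
$$\gamma_3x=(A/p^2,B)(x_1,x_2,px_3),\qquad\gamma_4x=(A/p,B).$$

Change variables by γ_i on 𝓛_i, and by γ₄ on 𝓛₇. This gives

$$Z(\nu_1)=p^{-2}Z(\kappa_1),\qquad Z(\nu_2)=p^{-4}Z(\kappa_2),\qquad Z(\nu_3)=p^{-4}Z(\kappa_3),$$
$$Z(\nu_4)\ll p^{-5}z,\qquad Z(\nu_7)\ll p^{-5}Z(\kappa_2).$$

Here the κ_i are the following counts:

- κ₀ counts pairs (α,v) with x̄_α singular at v.
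- κ₁ counts pairs consisting of a member x̄_α and a rational line on which it vanishes.
- κ₂ counts rational base points.
- κ₃ counts the pairs in κ₀ together with a lift of α modulo p² for which x_α(v) ≡ 0 (p²).

These satisfy

$$\kappa_0,\kappa_2\ll p+p^2\nu_4,\qquad\kappa_1\ll1+p\Phi+p^2\nu_4,\qquad\kappa_3\le\kappa_0+p\nu_1.$$

For κ₀, recall that at most two members have rank 1 if ν₄ = 0. For κ₁, at most three members are singular unless det(uA+vB) ≡ 0 (p), in which case p⁴ | D and Φ = 1. For κ₃, there is at most one lift unless x lies in the translate (α,v) of 𝓛₁.

It follows that Z(ν₁) ≪ z/p and Z(ν₂+ν₃+ν₄) ≪ z/p³. So z ≤ 1+O(z/p), and hence z ≪ 1; for bounded p use (7). Substituting Z(Φ) ≪ 1/p back gives Z(κ₁) ≪ 1. Therefore

$$Z(\nu_1),\,Z(\Phi)\ll p^{-2},\qquad Z(\nu_2+\nu_3+p^2\nu_4+p\nu_7)\ll p^{-3}.$$

Also ν₅ ≪ 1+p²ν₄, and ν₅ ≪ Φ+p²ν₄ on the orbit of a non-overramified K. This proves the claims for z, ψ₁ and ψ₂, and for ψ₃⁺ when K is overramified.

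Suppose that K is not overramified. Let Φ₂ be the indicator that the ring has index at least p² in the maximal order. We claim that b ≤ Φ₂ on the orbit of K. If ν₄ > 0, this follows by applying γ₄. Otherwise b = 1 forces the resolvent form det(uA+vB) to vanish modulo p, so its cubic ring has index at least p². The claim follows because K and its resolvent algebra have the same discriminant.

Changing variables by γ₁ gives Z(ν₁Φ₂) = p^{−2}Z(κ₁Φ) ≪ p^{−3}. Since Φ₂ ≤ ν₁Φ₂+ν₂+ν₃+ν₄, we obtain Z(ψ₃⁺) ≪ p^{−3}.

Finally, the substitution x₁ ↦ px₁ has determinant p⁸ and sends the dual of 𝓛₁ to the lattice b₁₁ ≡ b₁₂ ≡ b₁₃ ≡ 0 (p). So Z(ν̂₁) = p³Z(κ₀) ≪ p⁴. The dual of 𝓛₅ lies in γ₄V(ℤ_p), so Z(ν̂₅) ≪ p^{3−5+6}. ∎

## 5. The sieve and the smoothed count

Let φ_𝒫 be the periodic indicator of the points that are maximal and satisfy Σ at the primes of 𝒫. For squarefree q prime to 𝒫, let ψ_{i,q} be the product of the ψ_i over p | q. For a dyadic triple **Q** = (Q₁,Q₂,Q₃), put

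$$\phi_{\mathbf Q}=\phi_{\mathcal P}\sum\mu(q_1)\psi_{1,q_1}\psi_{2,q_2}\psi_{3,q_3},\qquad\phi^+_{\mathbf Q}=\phi_{\mathcal P}\sum\psi_{1,q_1}\psi_{2,q_2}\psi^+_{3,q_3}.$$

The sums run over Q_i ≤ q_i < 2Q_i with q₁q₂q₃ squarefree and prime to 𝒫. Each term is supported where q₁q₂q₃ | D. On nondegenerate points, Σ_**Q** φ_**Q** is the indicator of the maximal points satisfying Σ at every prime. Write

$$Q=Q_1,\qquad R=Q_2^2Q_3^3,\qquad N=QR.$$

**Lemma 7.** Let φ be φ_**Q** or φ⁺_**Q**. Summing over nondegenerate G(ℤ)-orbits,

$$\sum_x|\phi(x)||D(x)|^{-1-\varepsilon}\ll N^{-1+O(\varepsilon)},\qquad\sum_y|\hat\phi(y)||D(y)|^{-1-\varepsilon}\ll N^{4+O(\varepsilon)}.$$

*Proof.* Group the orbits by their algebra K. For fixed q₁,q₂,q₃, the contribution of K is at most |D_K|^{−1−ε} times a product of local sums (7), with exponent 1+ε on the determinant.

For p | q₁q₂q₃ the local functions are supported in p^{−2}V(ℤ_p), so the change of exponent costs p^{O(ε)}. The other primes contribute O(1) in total, by Proposition 6.

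Let a_i be the relevant sizes, and let n_i be the part of q_i at which K is overramified. The contribution of K is then

$$\ll N^{O(\varepsilon)}|D_K|^{-1-\varepsilon}\prod_iq_i^{a_i}\,n_i^2\gcd(q_i/n_i,D_K).$$

For fixed n_i and K, the greatest common divisor sums to O(|D_K|^{ε/6}Q_i/n_i) over q_i. Next sum over K by Lemma 3(c), and finally over the n_i. The result is O(N^{O(ε)}∏Q_i^{a_i+1}), which gives both bounds. ∎

**Proposition 8.** The limits in Theorem 1 exist. There is an absolute constant J such that, for every Σ and every smooth ψ supported in [1/3,3], formula (1) holds with error O(‖ψ‖_{C^J}X^{0.82}).

*Proof.* By Lemma 7, (2) and Phragmén–Lindelöf,

$$\beta(s)\xi(\phi_{\mathbf Q},s)\ll N^{-1/100}|s|^{O(1)}\qquad(\mathrm{Re}\,s\ge0.81).$$

Sum over **Q**, and subtract the non-S₄ algebras using Lemma 3(a). Let F_Σ(s) be the sum of |D_K|^{−s} over 𝓕(Σ). We find that βF_Σ is holomorphic and polynomially bounded on Re s > 0.81, uniformly in 𝒪.

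For finite 𝒪, comparison with (1) shows that the poles at 1 and 5/6 are at most simple, with residues C₁ and C_{5/6}. For general 𝒪, the functions βF attached to 𝒪∩[1,y] converge to βF_Σ for Re s > 1. By Vitali's theorem they converge locally uniformly for Re s > 0.81, so the polar parts converge too. Mellin inversion finishes the proof. ∎

## 6. High frequencies

Put δ = 1/450 and

$$L=X^{1/12},\qquad Y=L^{10-\delta}=X^{\frac56-\frac1{5400}},\qquad U=X/Y,\qquad T_1=L^{1.32}.$$

Fix a small η > 0 and put T₀ = X^η. We write A ≲ B for A ≪_η X^{Cη}B, with C absolute.

### 6.1 Reduction theory

Let G¹ = SL₂(ℝ)×SL₃(ℝ) and Γ = SL₂(ℤ)×SL₃(ℤ). The group Γ has index 2 in G(ℤ). For g = (g₂,g₃), let Δ(g) ≪ 1 be the product of the squared minima of the lattices g₂ℤ², g₃ℤ³ and g₃*ℤ³.

Every class in G¹/Γ has a representative g₀a, with g₀ bounded and

$$a=\big(\mathrm{diag}(t,t^{-1}),\ \mathrm{diag}(s_1^2s_2,\ s_1^{-1}s_2,\ s_1^{-1}s_2^{-2})\big),\qquad t,s_1,s_2\gg1.$$

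Then Δ ≍ t^{−2}s₁^{−6}s₂^{−6}, and Haar measure is ≪ Δ d^×t d^×s₁ d^×s₂. The element a multiplies the coordinates with indices 11, 12, 13, 22, 23, 33 by the *weights*

$$t^{\pm1}\cdot\big(s_1^4s_2^2,\ s_1s_2^2,\ s_1s_2^{-1},\ s_1^{-2}s_2^2,\ s_1^{-2}s_2^{-1},\ s_1^{-2}s_2^{-4}\big),$$

with t for A and t^{−1} for B. The numbers ℓ_i of the lattice g*V*_ℤ are comparable to these weights. Hence they satisfy

$$\ell_1\gg\Delta^{2/3},\qquad\ell\gg\Delta^{1/2},\qquad\ell_{12}\ll\Delta^{-2/3}.\tag{8}$$

Call {Δ ≥ L^{−0.7}} the *body* of G¹/Γ, and its complement the *cusp*.

Choose a smooth w ≥ 0, homogeneous of degree 0, supported in the nondegenerate points of our signature and compactly supported modulo scaling. Normalize it so that ∫_{G¹}w(gx)dg = 1 at all such points x. Choose a smooth χ ≥ 0, supported in (−1,1) and equal to 1 on I = (−log 2,0].

Put v(x) = log(|D(x)|/X). For invariant φ and Ω ⊂ G¹/Γ, define a measure m[φ,Ω] on ℝ by

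$$\int F\,dm[\phi,\Omega]=\frac12\int_\Omega\sum_{x\in V_{\mathbb Z}}\phi(x)\,w(gx)\,(\chi F)(v(x))\,dg.$$

When Ω = G¹/Γ, this counts G(ℤ)-orbits with weight φ(x)(χF)(v(x))/|Stab x|.

A contributing x has gx/L in a fixed compact subset of {D≠0}. Nondegenerate points are stable, so by the Hilbert–Mumford criterion only t,s₁,s₂ ≤ X^{O(1)} can contribute. We always restrict Ω to that range.

### 6.2 Frequency decomposition

Fix an even Schwartz function Ψ₀ whose Fourier transform equals 1 on [−1,1] and is supported in [−2,2]. Define Ψ by Ψ̂(t) = Ψ̂₀(t)−Ψ̂₀(2t). The letters T and T′ run over 2T₀, 4T₀, 8T₀, …. Put

$$E_T(m)=\sup_u\Big|\int\Psi(T(u-v))\,dm(v)\Big|,\qquad F^\flat=F*T_0\Psi_0(T_0\,\cdot).$$

Suppose that F ∈ L¹ has total variation O(1) and spectrum in [−U′,U′]. Then

$$\int F\,dm=\int F^\flat\,dm+O\Big(\sum_{T\le2U'}E_T(m)\Big).\tag{9}$$

To see this, decompose F dyadically in frequency and integrate by parts. A bounded function with spectrum outside (−T/2,T/2) has a primitive that is smaller by a factor O(1/T).

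Now let |m′| ≤ m. Apply (9) to a band-limited majorant of an interval of length 1/U′. For T ≥ U′ we get

$$E_T(m')\ll\sup_{|I'|=1/U'}m(I')\ll\frac{T_0}{U'}\,m(\mathbb R)+\sum_{T'\le2U'}E_{T'}(m).\tag{10}$$

### 6.3 The main estimate

**Proposition 9.** Let φ be φ_**Q** or φ⁺_**Q**, and let T ≤ 2U/N. Then E_T(m[φ,Ω]) ≲ Y in each of the following cases:

(a) T ≤ 4T₁, and Ω is arbitrary;

(b) Ω is the body.

*Proof.* We may assume |u| ≤ 2. Put

$$f(x)=w(x)\,\chi(\log|D(x)|)\,\Psi\big(T(u-\log|D(x)|)\big).$$

Expand Ψ as a Fourier integral. Then f̂(Ty) is an integral in 13 variables (x,t), with |t| ≍ 1 and phase

$$T\big[t(u-\log|D(x)|)-\langle x,y\rangle\big].$$

The critical points satisfy log|D(x)| = u and y = −t∇log D(x). For each sign of t there is at most one. It is nondegenerate, because (x,t) ↦ (t∇log D, log|D|) is a local diffeomorphism. The critical value is 12tT, and |t|¹² is a constant multiple of e^u|D(y)|. Stationary phase therefore gives, for every A,

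$$\hat f(Ty)=T^{-13/2}\sum_\pm W_\pm(y)\,e(\pm\tau|D(y)|^{1/12})+O_A\big(T^{-A}(1+|y|)^{-13}\big).\tag{11}$$

Here τ ≍ T, and W_± are as in Proposition 5. Since T ≥ X^η and all other parameters are polynomially bounded, the error term is negligible.

(a) By Poisson summation,

$$\sum_x\phi(x)f(gx/L)=X\sum_y\hat\phi(y)\hat f(Lg^*y).$$

Insert (11), take absolute values, extend Ω to G¹/Γ, and unfold. Lemma 7 gives

$$E_T\ll1+XT^{-13/2}\sum_{\substack{y\in\Gamma\backslash V_{\mathbb Q}\\|D(y)|\asymp T^{12}/X}}|\hat\phi(y)|\lesssim N^4T^{11/2}\ll U^4T_1^{3/2}=L^{9.98+4\delta}\le Y.$$

(b) We may assume T > T₁. Expand the factors of φ at 𝒫, q₂ and q₃ into additive characters. By (6), the absolute values of the coefficients, summed over q₂ and q₃, total ≲ Q₂⁵Q₃⁹ ≤ R³.

Put q = q₁. The function ψ_{1,q} is a sum of ≲ Q³ indicators of lattices 𝓛 ⊂ V_ℤ of index q⁵. For one character and one lattice, Poisson summation and (11) bound the sum over x by

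$$\frac{T^{11/2}}M\sum_\pm\Big|\sum_{y\in y_0+\Lambda}W_\pm(y)e(\pm\tau|D(y)|^{1/12})\Big|,\tag{12}$$

where

$$\Lambda=\ell_0^{-1}g^*\mathcal L^*,\qquad \ell_0=T/L,\qquad M\asymp\ell_0^{12}Q^5.$$

*The shape of Λ.* Since 𝓛* ⊃ V*_ℤ, (8) gives

$$\ell_1\gg\ell_0\Delta(g)^{2/3},\qquad\ell\gg\ell_0\Delta(g)^{1/2}.\tag{13}$$

Write q = q′q″, where 𝓛 is a translate of 𝓛₁ at the primes of q′ and of 𝓛₅ at the primes of q″. The group Γ acts transitively on such lattices. The map

$$x\mapsto(A/q'',\,q'B)(x_1/q',x_2,x_3)$$

sends the standard one to the lattice with b₂₂,b₂₃,b₃₃ ∈ q′ℤ, with a₃₃ ∈ q″^{−1}ℤ, and with all other coordinates integral. The inverse of this map is q′^{1/6}q″^{1/2}h, with h ∈ G¹.

In this way each 𝓛 determines a coset hΓ, equivariantly under Γ. Comparing the minima of the three lattices defining Δ gives Δ(gh) ≥ q^{−3}Δ(g).

Put Λ′ = (ℓ₀q′^{1/6}q″^{1/2})^{−1}(gh)*V*_ℤ. Then q′Λ ⊂ Λ′ and [Λ′:Λ∩Λ′] = q″. Passing to a sublattice of index q″ lowers any product of distinct ℓ_i by a factor at most O(q″), by Minkowski's second theorem.

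Put Δ_* = min(Δ(g),Δ(gh)), so that Δ_* ≫ L^{−0.7}Q^{−3}. Applying (8) to Λ′ gives

$$\ell\gg\ell_0Q^{1/6}\Delta_*^{1/2},\qquad\ell_{12}\ll\ell_0Q^{7/6}\Delta_*^{-2/3}.\tag{14}$$

*The saving.* We claim that the sums in (12) are O(M/S), where

$$S=Q^4R^3T^{11/2}\Delta_*/Y.$$

Suppose first that S ≥ 1. In Proposition 5 we have λ ≍ LQ^{−5/12}S^{1/6}. Use (13) and (14) to bound the three ratios in (3). Each bound increases with T, so we may evaluate it at T = 2U/N:

$$\begin{aligned}S^{4/5}/\ell_1&\ll L^{-1/5+21\delta/5}\,Q^{-1/5}R^{-1}\Delta_*^{2/15},\\ S^{4/5}\ell_{12}/T&\ll L^{-1/5+26\delta/5}\,Q^{-1/30}R^{-2}\Delta_*^{2/15},\\ S^2\lambda^{5/2}/\ell^5&\ll L^{-1/12+257\delta/24}\,Q^{-1/2}R^{-25/24}\Delta_*^{-1/12}\ll L^{-1/40+257\delta/24}.\end{aligned}$$

All three are O(1), so Proposition 5 proves the claim.

Suppose next that S < 1. The number of terms is

$$\ll M\max_{0\le k\le12}(\ell_1\cdots\ell_k)^{-1}.$$

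If ℓ₀Δ(g)^{2/3} ≥ 1, this is O(M) by (13). Otherwise

$$S\ll L^{-1/2+5\delta}\big(\ell_0\Delta(g)^{2/3}\big)^{3/2}\le L^{-0.48}.$$

Since ℓ₀ ≥ L^{0.32}, (13) gives ℓ₁ ≫ L^{−0.15} and ℓ ≫ L^{−0.03}. So every product ℓ₁⋯ℓ_k is ≫ L^{−0.36} ≫ S. This proves the claim.

*Summation.* We have shown that

$$E_T\lesssim YQ^{-4}\sum_{Q\le q<2Q}\int_{\rm body}\sum_{\mathcal L}\big(\Delta(g)^{-1}+\Delta(gh)^{-1}\big)\,dg.$$

Hecke correspondences preserve Haar measure, and ∫min(Δ^{−1},X^{O(1)})dg ≲ 1. There are ≲ Q⁴ lattices in all, so E_T ≲ Y. ∎

## 7. Proofs of the theorems

Let m_all be the measure attached to all maximal points satisfying Σ. Write m_all = m_gen+m_ng, where m_gen comes from S₄-fields and m_ng from the other algebras. Superscripts b and c denote the body and the cusp.

**Step 1: all algebras.** We claim that

$$E_T(m^b_{\rm all})\lesssim Y\ \text{ for all }T,\qquad E_T(m^c_{\rm all})\lesssim Y\ \text{ for }T\le2T_1.\tag{15}$$

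Only O(log³X) triples **Q** contribute. If T ≤ U/N, apply Proposition 9 to φ_**Q**.

If T > U/N, apply (10) with U′ = U/N and m = m[φ⁺_**Q**,Ω]. By Lemma 7 this measure has mass ≲ X/N, so the first term of (10) is ≲ X/U = Y. Proposition 9 bounds the other terms. In the cusp it applies because T′ ≤ 2U/N ≤ 4T₁.

**Step 2: non-S₄ algebras are rare in the body.** Let x be a maximal point that contributes at g. The group acts on O_K/ℤ ≅ ℤ³ through g₃*. The point gx/L lies in a compact subset of {D≠0}, and the structure constants are quadratic in x. Hence every element of O_K∖ℤ has a conjugate of absolute value ≫ L²Δ(g)^{1/2}. In the body this is ≫ L^{1.65}.

For large X, it follows that K has no nontrivial idempotent, and that any quadratic subfield has |D_k| ≫ L^{3.3}. Lemma 3(b) and the bound for A₄-fields give

$$m^b_{\rm ng}(\mathbb R)\ll X^{0.79}.$$

Lemma 3(a) and partial summation also give E_T(m_ng) ≪ X^{0.79}, since the smooth main terms contribute negligibly when T ≥ T₀. Now

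$$m^b_{\rm gen}=m^b_{\rm all}-m^b_{\rm ng},\qquad m^c_{\rm gen}=m^c_{\rm all}-m_{\rm ng}+m^b_{\rm ng}.$$

So (15) also holds with m_gen in place of m_all.

**Step 3: S₄-fields are rare in the cusp.** A point giving an S₄-field has (a₁₁,b₁₁) ≠ (0,0) and det A ≠ 0. Otherwise the conics would have a rational common point, or the resolvent would be reducible.

So such a point can contribute at g only if the weights of b₁₁, a₁₃ and a₂₂ are O(L). All weights are then O(L), except possibly the weights w₁₁ and w₁₂ of a₁₁ and a₁₂. The number of contributing points is

$$\ll X\big(1+w_{11}/L+w_{11}w_{12}/L^2\big).$$

Both Δw₁₁ and Δw₁₁w₁₂ are O(1). Integrating over the cusp gives m^c_gen(ℝ) ≲ XL^{−0.7}.

The measure m^c_gen is positive, so we may apply (10) with U′ = T₁. By Step 2, for every T ≥ T₁,

$$E_T(m^c_{\rm gen})\lesssim L^{12-0.7-1.32}+Y\ll Y.$$

Therefore **E_T(m_gen) ≲ Y for every T**.

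**Step 4: proof of Theorem 1.** The number of K ∈ 𝓕(Σ) with X/2 < |D_K| ≤ X is m_gen(I). Let F be the convolution of 1_I with UΨ₀(U·). Then

$$|1_I-F|(v)\ll\big(1+U\,\mathrm{dist}(v,\partial I)\big)^{-2}.$$

By (10), every interval of length 1/U has m_gen-measure ≲ Y. So (9) gives

$$m_{\rm gen}(I)=\int1_I^\flat\,dm_{\rm gen}+O\big(X^{O(\eta)}Y\big).$$

Apply Proposition 8 to ψ(y) = (χ·1_I^♭)(log y), whose C^J-norm is O(X^{Jη}). For σ = 1 and σ = 5/6,

$$\tilde\psi(\sigma)=\int_I\big(\chi e^{\sigma\,\cdot}\big)^\flat\,dv=\frac{1-2^{-\sigma}}\sigma+O(X^{-1}).$$

Sum over the dyadic ranges X, X/2, X/4, …, and take η small. This proves Theorem 1. ∎

**Proof of Theorem 2.** Let k be a noncyclic cubic field. By Heilbronn's correspondence [B2, §3], |Cl_k[2]|−1 is the number of S₄-quartic fields with resolvent k that are nowhere overramified and not totally complex. These fields have discriminant D_k.

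There are O(X^{1/2}) cyclic cubic fields, and each has |Cl_k[2]| ≪ X^{0.279} by [B+]. The sum in Theorem 2 therefore equals

$$\#\{k:0<\pm D_k\le X\}+\#\{K\in\mathcal F(\Sigma^\pm):|D_K|\le X\}+O(X^{0.779}).$$

Apply [TT, Theorem 1.1] and Theorem 1. The values of α^± follow from Bhargava's averages 5/4 and 3/2 [B2]. ∎
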